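\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{open}[theorem]{Open question}
\newcommand{\C}{\mathbb C}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cm}{c_{\mathrm m}}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\QD}{\mathrm{QD}}
\newcommand{\Haar}{\mathrm{Haar}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\bN}{\mathbf N}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}

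\title[A circle packing theorem for SLE loops]{The Kontsevich--Suhov problem for packings and\\ a circle packing theorem for SLE loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The SLE loop measure is the only measure on Jordan curves that satisfies conformal restriction with a given central charge. This is the Kontsevich--Suhov conjecture, proved by Baverez and Jego. We solve the corresponding existence and uniqueness problem for any finite family of disjoint Jordan domains with finitely many contact points, for every central charge $\cm<1$. The answer is the same as for round discs. A restriction law exists if and only if no three domains meet at a point and no two meet twice. It is then unique once the conformal type of the complement is fixed.

This is a counterpart for SLE$_\kappa$, $\kappa\in(0,4)$, of both Koebe's circle domain theorem and the Koebe--Andreev--Thurston theorem. In particular, each triangulation of the sphere is the contact graph of exactly one conformally covariant random packing of SLE$_\kappa$ loops. We describe the law explicitly by conformal welding, and we construct a random Apollonian packing with all the symmetries of the classical one.
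\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Background and overview}
Kontsevich and Suhov \cite{KS} conjectured that conformal restriction singles out one measure on Jordan curves for each central charge
\[
\cm=1-6\Big(\frac2{\sqrt\kappa}-\frac{\sqrt\kappa}2\Big)^2,\qquad \kappa\in(0,4].
\]
Existence was proved by Zhan \cite{Zhan}, after special cases in \cite{Werner,BD,KW}. The solution is the SLE$_\kappa$ loop measure $\nu$. Uniqueness is due to Werner \cite{Werner} for $\cm=0$ and to Baverez and Jego \cite{BJ} in general. Further uniqueness theorems, for one loop or one hull, are in \cite{CG,Xie}.

The SLE loop plays at central charge $\cm$ the role that the round circle plays at $\cm=-\infty$ (see \cite{CW}). The main rigidity theorems about circles, however, concern several circles at once. By Koebe's theorem, a finitely connected domain is conformally equivalent to a domain bounded by circles. By the Koebe--Andreev--Thurston theorem, a triangulation of the sphere is the contact graph of a circle packing. Both configurations are unique up to M\"obius maps; see \cite{Stephenson}. The purpose of this paper is to prove both statements for SLE loops, with conformal restriction in place of roundness. The Kontsevich--Suhov problem is the case of one loop.

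Restriction measures on several \emph{disjoint} loops are obtained by reweighting a product of copies of $\nu$; see \cite{KW,LM,JSW} and \cite[Section 8.2]{BJ}. The last reference also announces a conformal welding theorem for them, in work of Baverez, Jego, Sun and Wu. Our construction overlaps with these works when there are no contacts. Those measures give no mass to touching loops. To our knowledge, uniqueness for several loops was not known even in the disjoint case, and packings of SLE loops with a prescribed contact graph had not been constructed.

Our main inputs are the welding theorems of Ang--Holden--Sun \cite{AHSloop,AHSint} and Duplantier--Miller--Sheffield \cite{DMS}. The idea of identifying a Liouville field by resampling appears in \cite{ASY,AY}. Weldings of surfaces with corners of weight $\gamma^2/2$, the weight found at our contact points, appear in \cite{ARS,ASY,Wu}. Lemma~\ref{L:one} is a version of the one-loop theorem of \cite{BJ}. Its proof carries out a strategy suggested in \cite{Xie}, using the two-loop symmetry of \cite{KW}.

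\subsection{Existence and uniqueness of restriction laws}
We fix $\kappa\in(0,4)$, that is $\cm<1$, throughout.

\smallskip\noindent\textbf{Patterns.}
A \emph{pattern} is a finite non-empty family $(H_v)_{v\in V}$ of disjoint Jordan domains in $\Chat$, the \emph{holes}, whose boundary \emph{loops} $\eta_v$ have pairwise finite intersections. A point lying on at least two loops is a \emph{contact point}. We write
\[
K=\Chat\setminus\bigcup_v H_v,\qquad \Omega=\Chat\setminus\bigcup_v\overline{H_v},
\]
and assume that $0\in\Omega$. The components $\Omega_j$ of $\Omega$ are the \emph{faces}, and $\Omega_0$ is the face containing $0$. The pattern is \emph{simple} if no point lies on three loops and no two loops share two points. Every circle packing is simple. Conversely, by the circle packing theorem, every simple pattern has the contact graph of a circle packing.

\smallskip\noindent\textbf{Deformations.}
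A \emph{deformation} is a map $F:K\to\Chat$ that is conformal in $\Omega$ and extends to a homeomorphism of $\Chat$. Its image is a pattern with the same combinatorics and conformally equivalent faces. We call $F$ \emph{normalised} if $F(z)=z+O(z^3)$ at $0$. Every deformation is uniquely a M\"obius map composed with a normalised deformation $F^\#$. A measure $\mu^\#$ on normalised deformations thus defines a M\"obius invariant measure $\Haar\otimes\mu^\#$ on all deformations.

Let $\Lambda^*(A,B)$ be the renormalised mass of Brownian loops hitting both $A$ and $B$ \cite{FL}.

\begin{definition}\label{D:restriction}
A measure $\mu$ on deformations satisfies \emph{conformal restriction} if the measures
\begin{equation}\label{E:restriction}
\dd\mu_D(F)=\one_{F(K)\subset D}\,e^{\frac{\cm}2\Lambda^*(F(K),\partial D)}\,\dd\mu(F)
\end{equation}
obey $\Psi_*\mu_D=\mu_{D'}$ for every conformal map $\Psi:D\to D'$ between Jordan domains. A \emph{restriction law} for the pattern is a probability measure $\mu^\#$ on normalised deformations such that $\Haar\otimes\mu^\#$ satisfies conformal restriction.
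\end{definition}

This is the axiom of Kontsevich and Suhov, applied to the set $F(K)$. Finite mass modulo M\"obius maps takes the place of local finiteness. The maps $\Psi$ preserve the conformal type of the faces, so this type has to be fixed in any uniqueness statement.

\begin{theorem}\label{T:main}
Let $\cm<1$. A pattern has a restriction law if and only if it is simple. In that case the restriction law is unique.
\end{theorem}

For disjoint loops, this is the counterpart of Koebe's circle domain theorem. At the other extreme, let $G$ be a simple triangulation of the oriented sphere with at least four vertices. A \emph{$G$-packing} is a simple pattern whose embedded contact graph is $G$. Its faces are triangles, which have no conformal moduli.

\begin{corollary}[Circle packing theorem for SLE]\label{C:KAT}
There is exactly one probability measure on $G$-packings modulo M\"obius maps whose product with Haar measure satisfies conformal restriction.
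\end{corollary}

Each loop of these packings is an SLE$_\kappa$ loop, in the sense of Proposition~\ref{P:koebe}.

\subsection{Conformal welding}
The law can be written down explicitly. Set
\[
\gamma=\sqrt\kappa,\qquad Q=\frac\gamma2+\frac2\gamma,\qquad p=\frac{2Q}\gamma=1+\frac4{\gamma^2}.
\]
Let $S$ be the bordered surface formed by $K$ without its contact points. Section~\ref{S:fields} recalls the Liouville field $\LF_{\Chat}$ and the probability law $\QD_\ell$ of a rooted quantum disc of perimeter $\ell$. It also defines a measure $\LF_S$ on fields on $S$. This is a free boundary Gaussian field whose average, in each corner, descends like a three-dimensional Bessel process. Let $\ell_v$ be the quantum length of $\eta_v$.

\begin{theorem}\label{T:weld}
Let $\mu^\#$ be the restriction law of a simple pattern, and sample $(F,\Phi)$ from $\mu^\#\otimes\LF_{\Chat}$. Then the field $\phi=\Phi\circ F+Q\log|F'|$ and the quantum surfaces $\cD_v$ in the holes of $F(K)$ have joint law proportional to
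\begin{equation}\label{E:N}
\bN=\LF_S(\dd\phi)\prod_{v\in V}\ell_v^{-p}\,\QD_{\ell_v}(\dd\cD_v).
\end{equation}
The pair $(F,\Phi)$ is recovered from them by conformal welding.
\end{theorem}

\noindent\textbf{Proof strategy.}
Koebe's classical iteration makes one hole round at a time. Conformal restriction turns out to say that the law is unchanged when one hole is made into a fresh SLE loop. These moves are nonlinear, and each one displaces all the other loops. Adding an independent Liouville field turns them into Gaussian resampling operations. The steps are as follows.
\begin{itemize}
\item Any restriction law gives a $\sigma$-finite Gibbs measure for the free field on $S$.
\item Such measures can differ by their drifts in the corners. Euler's formula forces all drifts to vanish, and it rules out triple points.
\item A Gibbs measure without drift, with the integrability we have, is a multiple of $\LF_S$.
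\item The mass of $\bN$ modulo scaling is finite exactly when no two loops meet twice. In that case, welding produces a restriction law.
\end{itemize}

\subsection{Organisation and notations}
Section~\ref{S:fields} constructs $\LF_S$ and proves the finiteness criterion. Section~\ref{S:koebe} reformulates conformal restriction. Sections~\ref{S:unique} and~\ref{S:exist} prove uniqueness and existence. Section~\ref{S:app} contains the applications, and Section~\ref{S:open} lists open questions.

We use probabilistic language for $\sigma$-finite measures, and write $M[G]$ for $\int G\,\dd M$. The letter $C$ denotes a positive finite constant that may change from line to line. Brownian motions and Bessel processes run at speed $2$, and all Bessel processes have dimension three.

\section{Liouville fields on the faces of a pattern}\label{S:fields}

\subsection{Background}
On a bordered Riemann surface we use charts that send the boundary to a straight line. A \emph{field} is a family of distributions, one in each chart and even under reflection in boundary charts, related by $\psi^*\phi=\phi\circ\psi+Q\log|\psi'|$. A \emph{test function} has compact support, which may meet the boundary, and a smooth even reflection. Put
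\[
(u,u')_\nabla=\frac1{2\pi}\int\nabla u\cdot\nabla u',\qquad \langle\phi,u\rangle=-\frac1{2\pi}\int\phi\,\Delta u .
\]
The second pairing is computed by splitting $u$ into pieces supported in charts. It does not depend on the charts, because $\log|\psi'|$ is harmonic and even. Quantum length is the boundary chaos measure $e^{\gamma\phi/2}|\dd z|$. Adding a constant $t$ to $\phi$ multiplies the $p$-th power of any length by $e^{Qt}$.

Let $U$ be a relatively compact open set with piecewise smooth relative boundary $\partial U$, containing no whole component of the surface. The kernel $R_U$ replaces the field in $U$ by the harmonic extension of its values on $\partial U$, plus an independent Gaussian free field (GFF) vanishing on $\partial U$. Both terms have Neumann conditions on the boundary of the surface. If $M$ is $R_U$-invariant, the Cameron--Martin formula gives
\begin{equation}\label{E:CM}
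M[G(\phi+u)]=M\big[G(\phi)\,e^{\langle\phi,u\rangle-\frac12(u,u)_\nabla}\big]
\end{equation}
for $u$ supported in $U$ and $G\ge0$.

The measure $\LF_{\Chat}$ is the law of $h-2Q\log\max(|z|,1)+c$, where $h$ is the whole-plane GFF and $c$ has law $e^{-2Qc}\dd c$. The measure $\LF_\D$ is the law of $h+c$, where $h$ is the Neumann GFF in $\D$ and $c$ has law $e^{-Qc}\dd c$. In both cases $h$ has mean zero on $\partial\D$. These two measures are invariant under conformal automorphisms and under the kernels $R_U$. They satisfy \eqref{E:CM} for all test functions.

We use the following known results.
\begin{itemize}
\item[(W1)] \cite[Theorem 1.1]{AHSloop}, \cite[Theorem 1.2]{AHSint}. Let $\QD=\int\QD(\ell)\dd\ell$ be the unmarked quantum disc, for which $|\QD(\ell)|=C\ell^{-p-1}$. Weld two discs sampled from $\int\ell\,\QD(\ell)\otimes\QD(\ell)\,\dd\ell$ according to quantum length, with a uniform twist. Up to a constant, the result is the quantum sphere with an independent loop of law $\nu$. Embedding the quantum sphere or disc by Haar measure gives a multiple of $\LF_{\Chat}$ or $\LF_\D$, respectively.
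\item[(W2)] \cite[Theorems 1.2 and 1.5]{DMS}. Welding independent quantum wedges gives a wedge whose weight is the sum of the weights. Welding the two sides of a wedge gives a quantum cone of the same weight. The wedge of weight $2+\gamma^2$ and the cone of weight $4+\gamma^2$ have no logarithmic singularity at the origin.
\item[(W3)] \cite{RS,JS}. Almost every SLE$_\kappa$ loop has upper box dimension less than $2$ and is locally removable: a homeomorphism of an open set that is conformal off the loop is conformal.
\end{itemize}
We write $\QD_\ell$ for $\QD(\ell)$ normalised to mass one, with a root sampled from quantum length. This law is invariant under moving the root by a given length along the boundary.

Sample a loop from $\nu$, one of its two sides from counting measure, and a conformal map $f$ from $\D$ onto that side from Haar measure. The law $\hat\nu$ of $f$ is a measure on deformations of the one-hole pattern $K=\overline\D$. It is M\"obius invariant and satisfies conformal restriction, because $\nu$ does \cite{Zhan}. Write $\hat\nu=\Haar\otimes\sigma$.

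Fix a smooth probability density $\rho_0$ supported in a small disc around $0$. By the area theorem, normalised deformations are uniformly bi-Lipschitz on this disc. Hence, for normalised $F$,
\begin{equation}\label{E:zero}
F^*\Phi(\rho_0)\text{ has law }C(F)e^{-2Qc}\dd c\text{ under }\LF_{\Chat},\qquad C^{-1}\le C(F)\le C.
\end{equation}

\begin{proposition}\label{P:AHS}
Sample $(f,\Phi)$ from $\sigma\otimes\LF_{\Chat}$. Let $\cD$ be the quantum surface $\Chat\setminus f(\overline\D)$ rooted at $f(1)$, and let $\ell$ be the quantum perimeter of $\phi=f^*\Phi$. Then $(\phi,\cD)$ has law $C\ell^{-p}\LF_\D(\dd\phi)\QD_\ell(\dd\cD)$, and the two surfaces are glued by quantum length. The measure $\sigma$ is finite.
\end{proposition}

\begin{proof}
In the welding identity of (W1), embed the sphere by Haar measure and parametrise one side of the loop by Haar measure. One side of the identity becomes $\hat\nu\otimes\LF_{\Chat}$. On the other side, the parametrised disc has law $\LF_\D$ and the second disc contributes $\ell|\QD(\ell)|\QD_\ell$. Cancelling the Haar measure of the M\"obius group gives the first claim. Chaos measures have all negative moments \cite{RV}, so $\LF_\D[\ell^{-p};\phi(\rho_0)\in[0,1]]<\infty$. By \eqref{E:zero}, $\sigma$ is finite.
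\end{proof}

From now on $\sigma$ is normalised to be a probability measure.

\subsection{Construction}\label{SS:LF}
Consider any pattern. Uniformising each face by a circle domain gives $S$ the structure of a bordered Riemann surface. Each corner of a face at a contact point is an end of $S$, which we call a \emph{cusp}. The two sides of a cusp lie on different loops.

For each cusp $\alpha$, fix a chart $s+i\theta\in(-1,\infty)\times[0,\pi]$. Take these charts disjoint and away from the support of $\rho_0$. Let $S_T$ be $S$ with the parts $\{s\ge T\}$ removed. For $s\ge0$, let $X^\alpha_s$ be the average of the field over $\theta$. The field minus this average is its \emph{lateral part}. For $j\neq0$, fix a smooth probability density $\rho_j$ compactly supported in $\Omega_j\cap\C$, away from the cusps. Put $c_j=\phi(\rho_j)$ for all $j$.

If $\Omega_j$ has $k_j$ cusps, set $e_j=\chi(\Omega_j)-k_j/2$. Let $d_z$ be the number of loops through the contact point $z$. There are $\sum_zd_z$ cusps, and as many open arcs joining contact points. Euler's formula therefore reads
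\begin{equation}\label{E:euler}
|V|+\sum_je_j=2+\beta,\qquad\text{where }\beta=\sum_z\Big(\frac{d_z}2-1\Big)\ge0 .
\end{equation}
Note that $\beta=0$ exactly when no point lies on three loops.

Fix a smooth field $\phi_*$ that vanishes in the cusp charts and has $\phi_*(\rho_j)=0$ for all $j$. By Gauss--Bonnet, $\langle\phi_*,\one_{\Omega_j}\rangle=Qe_j$. Let $\mathcal H$ be the Hilbert space of functions $u$ of finite energy such that $u(\rho_j)=0$ for all $j$ and the $\theta$-average of $u$ is constant for $s\geq0$ in each cusp. Let $\tilde\phi=\phi_*+h$, where $h$ is the standard Gaussian field on $\mathcal H$, tilted by $e^{-\langle\phi_*,h\rangle}$.

Let $\cW$ be the following $\sigma$-finite measure on paths $B$ that start at $0$ and are bounded above. Its restriction to $\{\sup B\le m\}$ is $m$ times the law of $m-R$, where $R$ is a Bessel process started at $m$. It is a one-sided version of the measure studied in \cite{NRY}. Two standard properties of Bessel processes \cite{RY} translate as follows. By the $h$-transform description, $\cW$ is Wiener measure on $[0,T]$ followed by an independent copy of $\cW$. By Williams' decomposition, $\sup B$ has Lebesgue law, and after the time of the maximum $\sup B-B$ is a Bessel process started at $0$.

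\begin{definition}
Sample $\tilde\phi$ as above, $c_j$ from $e^{-Qe_jc_j}\dd c_j$ and $B^\alpha$ from $\cW$, all independently. Then $\LF_S$ is the law of
\[
\phi=\tilde\phi+\sum_jc_j\one_{\Omega_j}+\sum_\alpha B^\alpha_s\one_{\{s\ge0\text{ in }\alpha\}} .
\]
\end{definition}

All lengths $\ell_v$ are finite, since $\E\int_0^\infty e^{-\gamma R_s/2}\dd s<\infty$.

We also need the conditional laws in $S_T$. Let $\omega$ be a field on $S\setminus S_T$. It has averages $X_T^\alpha$ and lateral trace $Y$ on the segments $\{s=T\}$. Let $\tilde\PP^Y_T$ be the law of $\tilde\phi|_{S_T}$ given this lateral trace. Define
\begin{equation}\label{E:spec}
P_T^\omega=\tilde\PP_T^Y(\dd\tilde\phi)\prod_je^{-Qe_jc_j}\dd c_j\prod_\alpha\mathbb B_T^{X_0^\alpha\to X_T^\alpha}(\dd X^\alpha).
\end{equation}
Here $X_0^\alpha$ is determined by $\tilde\phi$ and the $c_j$, and $\mathbb B_T$ is the Brownian bridge measure with mass equal to the heat kernel.

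In a cusp, averages and lateral parts are orthogonal for the Dirichlet energy. So $P_T^\omega$ is the Gaussian measure on fields $\phi_*+u$ with action $\frac12(u,u)_\nabla+\langle\phi_*,u\rangle$ and boundary condition $\omega$. On a face without cusps it has infinite mass, because of the additive constant. In all cases it is $R_U$-invariant for $U\subset S_T$, and it satisfies \eqref{E:CM} for all $u$ of finite energy vanishing outside $S_T$. By the first property of $\cW$, the conditional measures of $\LF_S$ given $\omega$ are multiples of $P^\omega_T$. In particular $\LF_S$ is invariant under all the kernels $R_U$.

\subsection{Finiteness}
For $V'\subset V$, write $w_{V'}=\prod_{v\in V'}\ell_v^{-p}$.

\begin{proposition}\label{P:finite}
\textup{(i)} If the pattern is simple and $|V\setminus V'|\le1$, then $\LF_S[w_{V'};c_0\in[0,1]]<\infty$.

\textup{(ii)} If $\beta=0$ and two loops share two points, then $\LF_S[w_V;c_0\in[0,1]]=\infty$.
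\end{proposition}

\begin{proof}
(i) Let $J$ be a non-empty proper set of faces, and let $V(J)$ be the set of loops bordering them. We claim that
\begin{equation}\label{E:count}
\sum_{j\in J}e_j+|V(J)|\ge\frac52 .
\end{equation}
Keep only the holes in $V(J)$. The new pattern is simple. It has the faces in $J$ and at least one more. It has at least three loops, since a simple pattern with one or two loops has a single face. A face with $e\ge0$ is a disc with at most two cusps or an annulus without cusps. In a simple pattern, such a face is bounded by one or two whole loops, which leaves no room for a third. So every face of the new pattern has $e\le-1/2$. Applying \eqref{E:euler} to the new pattern proves \eqref{E:count}.

For a cusp $\alpha$ of the face $j$, put $y_\alpha=c_j+\sup B^\alpha$. It has Lebesgue law on $(c_j,\infty)$. Let $x_v$ be the largest of the numbers $c_j$ and $y_\alpha$ attached to faces and cusps along $\eta_v$. We bound $\ell_v$ from below by the length of one arc. If $x_v=c_j$, we use a fixed arc on the boundary of that face. If $x_v=y_\alpha$, we use the unit interval following the maximum of $B^\alpha$. By Williams' decomposition and the negative moments of chaos, $\ell_v^{-p}\le e^{-Qx_v}\xi_v$, where each conditional moment of $\xi_v$ given $(c_j),(y_\alpha)$ is bounded. By H\"older's inequality and a common translation of the variables, it is enough to show that $e^{-Q\mathcal E}$ is integrable on $\{c_0=0\}$, where
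\[
\mathcal E=\sum_je_jc_j+\sum_{v\in V'}x_v .
\]

Let $\delta=|V\setminus V'|$ and $J_t=\{j:c_j>t\}$, and put $N_t=\sum_{j\in J_t}e_j+\#\{v\in V':x_v>t\}$. By \eqref{E:euler}, $N_t=2-\delta$ for $t<\min_jc_j$. Therefore
\[
\mathcal E=\int_{\min c_j}^0\big(N_t-(2-\delta)\big)\dd t+\int_0^{\max(c_j,y_\alpha)}N_t\,\dd t .
\]
In the first integral $J_t$ is non-empty and proper, so the integrand is at least $1/2$ by \eqref{E:count}. In the second integral $J_t$ is proper. If it is non-empty, then $N_t\ge3/2$. If it is empty, then some $y_\alpha$ exceeds $t$. Since a cusp borders two loops, $N_t\ge2-\delta\ge1$. Hence $\mathcal E\ge\frac12\max(|c_j|,|y_\alpha|)$, which proves (i).

(ii) Suppose that $\eta_u$ and $\eta_v$ meet at least twice. The pattern formed by these two holes has at least two faces, each a disc with two cusps. Choose one that does not contain $0$. Let $J$ and $V_1$ be the faces and holes of the full pattern lying in it. Formula \eqref{E:euler} for the holes $V_1\cup\{u,v\}$ gives $\sum_{j\in J}e_j+|V_1|=0$.

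Subtracting $1$ from the field on the faces in $J$ therefore preserves the measure $w_{V\setminus\{u,v\}}\LF_S$. It decreases $\ell_u$ and $\ell_v$, and it does not change $c_0$. Fix $j\in J$. The $w_V\LF_S$-mass of $\{c_0\in[0,1],\ c_j\in[-n,1-n)\}$ is then positive and non-decreasing in $n$. The sum over $n$ is infinite.
\end{proof}

\section{One loop at a time}\label{S:koebe}

We need the one-loop theorem for parametrised loops. This is not literally the statement of \cite{BJ}, so we give a proof. Its last step is the moment argument of \cite[Proposition 2.1]{Xie}.

\begin{lemma}\label{L:one}
The only restriction law for $K=\overline\D$ is $\sigma$.
\end{lemma}

\begin{proof}
Let $\sigma'$ be a restriction law. Let $\hat\nu'$ be the restriction of $\Haar\otimes\sigma'$ to maps with bounded image. Write
\[
f=b+e^{t+i\theta}\frac{f^\#}{1-af^\#},\qquad\text{so that}\qquad\Haar=e^{-2t}\dd t\,\dd\theta\,\dd^2a\,\dd^2b .
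\]
Then $|f'(0)|^2\hat\nu'=\dd^2b\,\dd\theta\,\nu'(\dd\eta)$, where $\eta=e^{-i\theta}(f(\partial\D)-b)$. The measure $\nu'$ is scale invariant and lives on loops separating $0$ from $\infty$. It has finite mass modulo scaling, because $|a|\le2$ by Bieberbach's theorem. It also determines $\sigma'$.

Define a kernel $P(\eta,\dd\eta')=e^{\frac{\cm}2\Lambda^*(\eta,\eta')}\nu(\dd\eta')$, restricted to loops $\eta'$ that separate $\eta$ from $\infty$ and bound with it an annulus of modulus in $[1,2]$. The measure $\pi=P(\partial\D,\cdot)$ is non-zero by scale invariance of $\nu$. It is also finite. Indeed, after an inversion its loops surround $0$, lie in a fixed compact subset of $\D$, and have diameter bounded below. This set of loops has finite $\nu$-mass, and $\Lambda^*(\partial\D,\cdot)$ is bounded on it.

Consider the measure $|f'(0)|^2\hat\nu'(\dd f)P(f(\partial\D),\dd\eta')$, and fix $\eta'$ with interior $D$. The measure $\hat\nu'_D$ is conformally invariant. So are the modulus and the ratio of $|f'(0)|$ to the conformal radius $\mathrm{CR}(b,D)$. The law of $(b,\theta)$ is therefore $\mathrm{CR}(b,D)^2$ times an invariant measure on the unit tangent bundle of $D$. This law is $\sigma$-finite because $\pi$ is finite. So it equals $C\one_{b\in D}\dd^2b\,\dd\theta$, with $C$ independent of $D$. In other words, $\nu'P=C\nu$ on loops separating $0$ from $\infty$.

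It remains to see that $\nu'P$ determines $\nu'$. Describe a loop modulo scaling by its exterior map $g(z)=z(1+\sum_{n\ge1}b_nz^{-n})$. Each coefficient $b_n$ is bounded. By conformal restriction of $\nu$, the kernel $P$ replaces $g$ by $e^{-s}g(e^sk)$. Here $e^sk$, with $s\ge0$ and $k'(\infty)=1$, is the exterior map of an independent sample of $\pi$. The new $n$-th coefficient is $e^{-ns}b_n$ plus an affine function of $b_1,\dots,b_{n-1}$ with bounded coefficients.

Give $b_n$ and $\bar b_n$ degree $n$. On polynomials of degree at most $N$, the kernel $P$ is then triangular, with diagonal entries $\int e^{-ns}\dd\pi>0$. Hence it is invertible there, and $\nu'P$ determines all moments of the coefficients under $\nu'$. So $\sigma'$ is unique.
\end{proof}

Now take any pattern. For a deformation $F$ and $v\in V$, factor
\[
F=f_v\circ g_v .
\]
Here $f_v$ maps $\D$ conformally onto the side of $F(\eta_v)$ containing $F(0)$, and $g_v:K\to\overline\D$ satisfies $g_v(0)=0$ and $g_v'(0)>0$. The map $g_v$ records all the other loops, seen in the uniformised complement of the hole $v$.

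\begin{proposition}\label{P:koebe}
A probability measure $\mu^\#$ is a restriction law if and only if, for every $v$, the normalised map $f_v^\#$ has law $\sigma$ and is independent of $g_v$.
\end{proposition}

\begin{proof}
Let $\mu=\Haar\otimes\mu^\#$. If $F(K)\subset D$, the connected set $\Chat\setminus D$ lies in exactly one hole. It lies in the hole $v$ if and only if $f_v(\overline\D)\subset D$. In that case $\Lambda^*(F(K),\partial D)=\Lambda^*(f_v(\overline\D),\partial D)$. A conformal map $\Psi$ on $D$ preserves the index $v$ and sends $(f_v,g_v)$ to $(\Psi\circ f_v,g_v)$.

So $\mu$ satisfies conformal restriction if and only if, for every $v$ and every Borel set $B$, the law of $f_v$ under $\one_{g_v\in B}\,\mu$ does. Haar measure is bi-invariant, so this law is $\Haar\otimes\sigma_B$, where $\sigma_B$ is the law of $f_v^\#$ under $\one_{g_v\in B}\,\mu^\#$. By Lemma~\ref{L:one}, the condition is $\sigma_B=|\sigma_B|\,\sigma$.
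\end{proof}

\section{Uniqueness of restriction laws}\label{S:unique}

Let $\mu^\#$ be a restriction law for an arbitrary pattern. Sample $(F,\Phi)$ from $\mu^\#\otimes\LF_{\Chat}$. Put $\phi^v=f_v^*\Phi$ and $\phi=F^*\Phi=g_v^*\phi^v$. Let $\cD_v$ be the quantum surface in the hole $v$, rooted at the image of a fixed point of $\eta_v$. Let $m_v$ be the law of $g_v$. Propositions~\ref{P:AHS} and~\ref{P:koebe}, together with M\"obius and rerooting invariance, show that
\begin{equation}\label{E:onehole}
(g_v,\phi^v,\cD_v)\text{ has law }C\,m_v(\dd g_v)\,\ell_v^{-p}\LF_\D(\dd\phi^v)\,\QD_{\ell_v}(\dd\cD_v).
\end{equation}
In particular, $\phi$ is a field on $S$ up to the boundary. The pair $(g_v,\phi^v)$ determines $\phi$ and the other discs. Hence, given $\phi$, the discs $\cD_v$ are independent with laws $\QD_{\ell_v}$.

Let $M'$ be the law of $\phi$, and put $M=w_V^{-1}M'$. By \eqref{E:zero} and the definition of $\LF_{\Chat}$,
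\begin{equation}\label{E:scaling}
M'(|c_0|\le m)<\infty\quad\text{for all }m>0,\qquad M[G(\phi+t)]=e^{Q(2-|V|)t}M[G].
\end{equation}
We will show that $M$ is a multiple of $\LF_S$.

\subsection{The Gibbs property}

\begin{lemma}\label{L:gibbs}
For every $T>0$, the conditional measures of $M$ given the field $\omega$ outside $S_T$ are multiples of $P^\omega_T$.
\end{lemma}

\begin{proof}
Suppose that the closure of $U$ meets no loop other than $\eta_v$. Then $R_U$ does not change the lengths of the other loops. By \eqref{E:onehole} and the resampling invariance of $\LF_\D$, the measure $M$ is $R_U$-invariant.

Now let $U$ be a union of collars in $S_T$ with disjoint closures, one along each component of $S_T\cap\partial S$. Let $U'$ be the complement in $S_T$ of thinner closed collars. By the first paragraph, almost every conditional measure $M^\omega$ is invariant under $R_U$ and $R_{U'}$. So is $P_T^\omega$.

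Apply $R_U$ and then $R_{U'}$ to a given field with boundary condition $\omega$. The result is Gaussian, and its covariance does not depend on the initial field. Its Cameron--Martin space is the sum of those of the two GFFs. By a partition of unity, this is the space of all finite energy functions vanishing outside $S_T$.

Take two initial fields. After the first step, the means differ in $U$ by a harmonic function that vanishes on $\{s=T\}$ and has Neumann conditions on $\partial S$. By reflection, this difference is smooth near the closure of $S_T\setminus U'$. After the second step, it therefore has finite energy. So the two-step laws from all initial fields are mutually absolutely continuous.

It follows that both invariant measures are equivalent to these laws, and $M^\omega=rP_T^\omega$ for a density $r$. Invariance under $R_U$ means that $r$ is almost everywhere a function of the field outside $U$. The same holds for $U'$. Thus $r$ is unchanged by the two steps. Since the two-step law is equivalent to $P_T^\omega$, the density $r$ is constant.
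\end{proof}

\subsection{Behaviour in the cusps}
Fix $m>0$, and let $\PP$ be $M'$ conditioned on $|c_0|\le m$. In the cusp $\alpha$, write the lateral trace on $\{s=T\}$ as $\sum_{n\ge1}Y^\alpha_n\cos n\theta$. Its harmonic extension towards smaller $s$ is
\[
\mathfrak r^\alpha_T(s+i\theta)=\sum_{n\ge1}Y_n^\alpha e^{-n(T-s)}\cos n\theta .
\]
We measure the size of the lateral data by
\[
\Gamma_T=\sum_\alpha\Big(\sum_{n\ge1}\frac{|Y_n^\alpha|}{n^2}+\sum_{\theta\in\{0,\pi\}}\int_0^1x^{\gamma^2/4}e^{\frac\gamma2\mathfrak r_T^\alpha(T-x+i\theta)}\dd x\Big).
\]

\begin{lemma}\label{L:apriori}
Under $\PP$, we have $X_s^\alpha\to-\infty$ almost surely, and $(\Gamma_T)_{T\ge1}$ is tight.
\end{lemma}

\begin{proof}
Consider a cusp whose side $\theta=0$ lies on $\eta_v$; the other side is symmetric. By \eqref{E:onehole}, $\phi=g^*h$ up to a finite additive constant, where $g=g_v$. The law of $(g,h)$ is absolutely continuous with respect to the product of $m_v$ and the Neumann GFF in $\D$. Both claims pass to absolutely continuous laws. So we fix $g$ and let $h$ be the GFF. We use two facts.

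First, $g$ extends by reflection to a univalent map on $(-1,\infty)\times(-\pi,\pi)$. By Koebe's distortion theorem, for $s,s'\ge0$ with $|s-s'|\le1$,
\begin{equation}\label{E:koebe}
\Big|\log\Big|\frac{g'(s+i\theta)}{g'(s')}\Big|\Big|\le C\log\frac{2\pi}{\pi-\theta}.
\end{equation}
Second, test $h\circ g$ against a signed measure of total mass zero on the half-strip. The variance is at most that for the Neumann GFF of the half-strip. This holds because restricting a function decreases its Dirichlet energy.

Put $z_n=n+i\pi/2$ and $r_n=|g'(z_n)|$. By \eqref{E:koebe}, $r_n$ is comparable to the length of the arc $g([n,n+1])\subset\partial\D$. So $\sum_nr_n<\infty$. Let $a_n$ be the average of $h\circ g$ on the circle of radius $1/2$ around $z_n$. The covariance of $h$ is $-\log|z-z'|-\log|1-z\bar z'|$, and $1-|g(z_n)|\ge r_n/C$. Hence $a_n$ has variance at most $2\log(1/r_n)+C$.

By the two facts, the Gaussian process $X_s-a_n-Q\log r_n$ on $[n,n+1]$ has bounded mean and variance. Its increments have variance at most $2|s-s'|$. Its supremum therefore has Gaussian tails, uniformly in $n$. Since $Q>2$, for small $\varepsilon>0$ the event $\{\sup_{[n,n+1]}X>\varepsilon\log r_n\}$ has probability at most $Cr_n$. The Borel--Cantelli lemma gives $X_s\to-\infty$.

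The same facts give $\E|Y_n^\alpha|\le C$. They also show that $\mathfrak r_T^\alpha(T-x)$ has bounded mean and variance at most $2\log(1/x)+C$. For the mean, we integrate \eqref{E:koebe} against a Poisson kernel that is bounded near $\theta=\pi$. Thus $x^{\gamma^2/4}\,\E\, e^{\gamma\mathfrak r_T^\alpha(T-x)/2}\le C$. Each term of $\Gamma_T$ is therefore tight.
\end{proof}

The next lemma uses Euler's formula to fix the behaviour in every cusp at once.

\begin{lemma}\label{L:drift}
We have $\beta=0$. Moreover, $X_T^\alpha/T\to0$ in $\PP$-probability for every cusp $\alpha$.
\end{lemma}

\begin{proof}
Let $u_T=(1-s/T)_+$ for $s\ge0$ in each cusp, and $u_T=1$ elsewhere. With $k$ the total number of cusps,
\[
(u_T,u_T)_\nabla=\frac k{2T},\qquad\langle\phi,u_T\rangle=Q\sum_je_j-Z_T,\qquad\text{where }Z_T=\sum_\alpha\frac{X_T^\alpha-X_0^\alpha}{2T}.
\]
By Lemma~\ref{L:gibbs}, formula \eqref{E:CM} applies to $-tu_T$. Combining it with \eqref{E:scaling} and \eqref{E:euler} gives
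\[
M\big[G(\phi+t(1-u_T))\big]=M\big[G(\phi)\,e^{t(Z_T-Q\beta)-t^2k/4T}\big].
\]
Take $G=w_V\one_{|c_0|\le m}$. The shift does not change $c_0$, so
\[
\E\big[e^{t(Z_T-Q\beta)}\big]=e^{t^2k/4T}\,\E\Big[\frac{w_V(\phi+t(1-u_T))}{w_V(\phi)}\Big].
\]
The ratio is at most $e^{Q|V||t|}$. It tends to $1$, because the lengths are finite and $u_T\to1$ pointwise. Taking $t=\pm1$ gives $\E\cosh(Z_T-Q\beta)\to1$. Hence $Z_T\to Q\beta\geq 0$ in probability. By Lemma~\ref{L:apriori}, each summand of $Z_T$ has non-positive upper limit. So $\beta=0$, and each summand tends to $0$ in probability.
\end{proof}

Let $E_T$ be the event that $\Gamma_T\le b_T$, that the boundary outside $S_T$ has quantum length at most $1$, and that
\[
\sup_{s\ge T}X_s^\alpha\le-b_T^2\quad\text{and}\quad X_T^\alpha\ge-T/b_T\qquad\text{for all }\alpha .
\]
It depends only on the field outside $S_T$. By the last two lemmas, we can let $b_T\to\infty$ so slowly that $b_T\le T/2$ and $\PP(E_T)\to1$. Let
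\[
A_T=\{|c_j|\le m\text{ for all }j,\ X_s^\alpha\le m\text{ for all }\alpha\text{ and }s\in[0,T]\},\qquad A=\bigcap_TA_T.
\]

\begin{lemma}\label{L:bridge}
The following hold as $T\to\infty$, uniformly over $\omega\in E_T$.

\textup{(i)} The laws $P_T^\omega(\cdot\,|A_T)$ converge to $\LF_S(\cdot\,|A)$ in finite-dimensional distributions.

\textup{(ii)} Under $P_T^\omega(\cdot\,|A_T)$, the expected quantum length of $S_T\cap\partial S$ is bounded.
\end{lemma}

\begin{proof}
Let $\tilde\phi_T$ be defined like $\tilde\phi$, using the subspace of $\mathcal H$ of functions that are constant on $\{s\ge T\}$ in each cusp. These subspaces increase to a dense subspace, so $\tilde\phi_T\to\tilde\phi$ in law. Under $\tilde\PP_T^Y$, the field is $\tilde\phi_T$ plus the least-energy extension of $Y$. This extension differs by $O(b_Te^{-T})$, uniformly, from the functions $\mathfrak r_T^\alpha$ cut off smoothly in $0\le s\le1$. Moreover,
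\begin{equation}\label{E:r}
|\mathfrak r_T^\alpha(s+i\theta)|\le Cb_Te^{-(T-s)}\qquad\text{for }s\le T-1 .
\end{equation}

Put $R^\alpha=m-X^\alpha$ and $\lambda_\alpha=R_T^\alpha/2T$. On $E_T$ we have $\lambda_\alpha\to0$. Apply the reflection principle in \eqref{E:spec}. Given $A_T$, the pair $(\tilde\phi,(c_j))$ then has a density proportional to
\begin{equation}\label{E:density}
\prod_j\one_{|c_j|\le m}\prod_\alpha\one_{R_0^\alpha>0}\,e^{-(R_0^\alpha)^2/4T}\,\frac{\sinh(\lambda_\alpha R_0^\alpha)}{\lambda_\alpha}
\end{equation}
with respect to $\tilde\PP_T^Y\otimes\prod_je^{-Qe_jc_j}\dd c_j$. Given this pair, the $R^\alpha$ are independent Bessel bridges.

The second product in \eqref{E:density} converges to $\prod_\alpha(R_0^\alpha)_+$. For large $T$ it is at most $\prod_\alpha e^{|R_0^\alpha|}$, which is uniformly integrable. A Bessel bridge of duration $T$ whose endpoint is $o(T)$ converges locally to a Bessel process. These limits describe $\LF_S(\cdot\,|A)$, which proves (i).

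For (ii), the boundary of $S_0$ has bounded expected length. On a side of a cusp, quantum length is $e^{\gamma(m-R_s)/2}$ times the chaos of the lateral part. A Bessel bridge is stochastically larger than the bridge with the same endpoint started at $0$. The latter is the norm of a three-dimensional Brownian bridge. Bounding its density, or keeping only one coordinate, gives respectively
\[
\E e^{-\gamma R_s/2}\le C\big(1+\min(s,T-s)\big)^{-3/2},\qquad \E e^{-\gamma R_s/2}\le e^{-\gamma sR_T/2T+(T-s)}.
\]
Both bounds hold for every starting point.

The lateral part of $\tilde\phi_T$ vanishes on $\{s=T\}$. So the expected lateral chaos has density at most $C\min(1,T-s)^{\gamma^2/4}e^{\gamma\mathfrak r_T/2}$. By Girsanov's theorem this stays true after weighting by \eqref{E:density}, since the lateral part has bounded covariance with each $R_0^\alpha$.

On $[0,T-b_T]$, the function $\mathfrak r_T$ is bounded by \eqref{E:r}, and the first bound gives a bounded contribution. On $[T-b_T,T]$ we use the second bound with $R_T\ge b_T^2$. We control $\mathfrak r_T$ by \eqref{E:r}, and by $\Gamma_T\le b_T$ on the last unit interval. This contribution is at most $Ce^{-\gamma b_T^2/4+Cb_T}$, which tends to $0$.
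\end{proof}

\subsection{Identification of the field}

\begin{proposition}\label{P:unique}
A pattern that has a restriction law is simple. The restriction law is unique and satisfies the conclusion of Theorem~\ref{T:weld}.
\end{proposition}

\begin{proof}
Note that $A_T\cap E_T=A\cap E_T$. By Lemma~\ref{L:gibbs}, Lemma~\ref{L:bridge}(ii) and Markov's inequality, at least half of the $M$-mass of this event lies on fields whose total boundary length is at most $C$. On such fields $w_V$ is bounded below. Therefore
\[
M(A\cap E_T)\le C\,M'(|c_0|\le m)
\]
for large $T$. Along a subsequence, $\one_{E_T}\to1$ almost everywhere on $A$. Fatou's lemma gives $M(A)<\infty$.

Let $G$ be a bounded continuous function of finitely many test averages of $\phi$. Dominated convergence and Lemma~\ref{L:bridge}(i) give
\[
M[G;A]=\lim_TM[G;A_T\cap E_T]=M(A)\,\LF_S[G\,|A].
\]
As $m\to\infty$, the events $A$ exhaust both measures. Hence $M=C\,\LF_S$.

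By Lemma~\ref{L:drift}, no point lies on three loops. By \eqref{E:scaling} and Proposition~\ref{P:finite}(ii), no two loops meet twice. So the pattern is simple. We have also shown that $(\phi,(\cD_v))$ has law $C\,\bN$.

Finally, these data determine $(F,\Phi)$. Two realisations differ by a homeomorphism of $\Chat$ that is conformal off the loops. By Proposition~\ref{P:koebe} and (W3), it is conformal off the contact points, so it is a M\"obius map. By the normalisation it is the identity. Thus $\mu^\#\otimes\LF_{\Chat}$ is determined up to a constant, and the probability measure $\mu^\#$ is unique.
\end{proof}

\section{Existence of restriction laws}\label{S:exist}

Let the pattern be simple. Sample $(\phi,(\cD_v))$ from the measure $\bN$ of \eqref{E:N}. Glue each $\cD_v$ to $\eta_v$ by quantum length, with its root at a fixed point of $\eta_v$. The result is a topological sphere $\Sigma$ containing $K$. We first give $\Sigma$ a conformal structure and a field. We then show that the field is independent of the loops.

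\subsection{Local welding}
Let $U$ be a half-disc, relatively compact in a boundary chart of $S$, whose diameter $I$ lies on $\eta_w$. Let $O\subset\Sigma$ be the union of $U$ and the interior of $\cD_w$.

\begin{lemma}\label{L:arc}
Almost everywhere, the conformal structures and fields of the two pieces extend to $O$. In this structure $I$ is a conformal image of an arc of an SLE$_\kappa$ loop.

Let $\psi:O\to\D$ be the uniformising map, normalised at a fixed interior point of $U$, and let $u\in C_c^\infty(\D)$. Adding $u\circ\psi$ to the field does not change the gluing. Formula \eqref{E:CM} holds for this operation under $\ell_v^p\bN$, for each $v\ne w$.
\end{lemma}

\begin{proof}
Reroot $\cD_w$ at an endpoint of $I$. Condition on the other discs and on $\phi$ outside $U$. Let $\mathfrak h$ be the harmonic extension of $\phi$ into $U$, and let $L$ be the length of $\eta_w\setminus I$. The conditional law $\Pi_{\mathfrak h,L}$ of $(\phi|_U,\cD_w)$ depends only on $(\mathfrak h,L)$. Indeed, the field is $\mathfrak h$ plus a GFF, weighted by $(L+\ell(I))^{-p}$, and the disc has law $\QD_{L+\ell(I)}$.

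The same conditional law occurs in the one-loop setting of Proposition~\ref{P:AHS}, with $U$ placed in a boundary chart of $\D$. There $O$ is an open subset of $\Chat$ determined by $f$, so the first assertion holds. The function $u\circ\psi$ is also determined by $f$. So \eqref{E:CM} for $\LF_{\Chat}$, given $f$, proves the formula in that setting.

Adding $u\circ\psi$ multiplies the length measures on the two sides of $I$ by the same function, and it leaves those on $\eta_w\setminus I$ unchanged. It therefore preserves the gluing. It also preserves $(\mathfrak h,L)$. Hence all the assertions hold under $\Pi_{\mathfrak h,L}$, for almost every $(\mathfrak h,L)$ in the one-loop setting.

It remains to check that a null set of pairs $(\mathfrak h,L)$ there is also null for $\bN$. Let $U^+$ be a slightly larger half-disc. In both settings, the field on $U^+$ has the null sets of a Neumann GFF plus a Lebesgue constant. Condition on this field, and apply \eqref{E:CM} to multiples of non-negative functions supported outside $U^+$. This shows that the length of $\eta_w\setminus U^+$ has an absolutely continuous law in both settings. In the one-loop setting this law is equivalent to Lebesgue measure on $(0,\infty)$, because the supports can exhaust the remaining arc. This proves the claim on null sets.
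\end{proof}

By (W3), these local structures are compatible on overlaps. So are the fields. They have local H\"older regularity $-\varepsilon$ for every $\varepsilon>0$, and such a distribution cannot be supported on a set of upper box dimension less than $2$ unless it vanishes. Thus $\Sigma$ minus the contact points is a Riemann surface carrying a field.

Call a field \emph{regular} at a puncture if, in a chart centred at the puncture, $\phi(r\,\cdot)/\log r\to0$ as $r\to0$ in the sense of distributions on $\C\setminus\{0\}$. At a boundary puncture we use the even reflection of the field. This property does not depend on the chart, and a GFF has it almost surely at any fixed point.

\begin{lemma}\label{L:contact}
Let $z\in\eta_v\cap\eta_w$. Almost everywhere, the conformal structure of $\Sigma$ extends across $z$, and the field is regular at $z$. The field on the surface $\Sigma\setminus\cD_v$ is regular at the boundary point $z$.
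\end{lemma}

\begin{proof}
Four quantum surfaces meet at $z$: two discs and two cusps. We compare their germs with those of independent wedges.

Given $\phi$, the two discs rerooted at $z$ are independent, with laws $\QD_{\ell_v}$ and $\QD_{\ell_w}$. The germ of a quantum disc at its root is absolutely continuous with respect to that of a wedge of weight $2$. This follows from the strip descriptions in \cite{DMS} for almost every perimeter, and by scaling for every perimeter.

Near its origin, a wedge of weight $\gamma^2/2$ is the stationary lateral field on a strip minus an independent Bessel process \cite{DMS}. In the cusps, the lateral parts are independent lateral GFFs vanishing on $\{s=0\}$, plus independent harmonic terms that decay exponentially. So far out, their joint law is absolutely continuous with respect to that of independent stationary lateral fields. On $\{\sup X^\alpha\le m\}$, with $m>0$, the process $m-X^\alpha$ is a Bessel process. A Bessel process, after its last visit to a level, is that level plus a Bessel process from $0$. So the germ of $X^\alpha$, modulo translation of $s$, has the same null sets as for the wedge.

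The four germs are therefore jointly absolutely continuous with respect to independent wedges of weights $2,\gamma^2/2,2,\gamma^2/2$. They are glued by quantum length measured from $z$. By (W2), the four wedges weld to a cone of weight $4+\gamma^2$. The three other than $\cD_v$ weld to a wedge of weight $2+\gamma^2$. Neither surface has a logarithmic singularity, so both fields are regular at the origin. The assertions depend only on the germs, and the lemma follows.
\end{proof}

So $\Sigma$ is a Riemann sphere. Its normalised uniformising map defines a deformation $F$ and a field $\Phi$. We define $f_v$, $g_v$ and $\phi^v=f_v^*\Phi$ as before. The pair $(g_v,\phi^v)$ depends only on $\phi$ and on the discs other than $\cD_v$.

\subsection{Independence of the field and the loops}

\begin{proposition}\label{P:indep}
Under $\ell_v^p\bN$, the pair $(g_v,\phi^v)$ has law $m_v\otimes\LF_\D$ for some $\sigma$-finite measure $m_v$.
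\end{proposition}

\begin{proof}
Adding one constant to all the fields preserves the gluing and rescales the laws $\QD_\ell$. By \eqref{E:euler}, $\sum_je_j+|V|-1=1$. Hence
\[
\ell_v^p\bN=e^{-Qc_0}\dd c_0\otimes\bN_0,
\]
where $\bN_0$ is a measure on configurations with $c_0=0$. It is finite by Proposition~\ref{P:finite}(i).

Let $\mathcal Z\subset\overline\D$ be the image of the contact points under $g_v$. Formula \eqref{E:CM} holds under $\ell_v^p\bN$ for two kinds of shifts. The first kind are test functions on $S$ whose support meets no loop other than $\eta_v$; for these it follows from the resampling invariance of $\LF_S$. The second kind are the functions of Lemma~\ref{L:arc} with $w\neq v$.

Seen in $\D$, all these functions are determined by $g_v$, and adding them does not change $g_v$. So \eqref{E:CM} also holds for their finite sums. By a partition of unity, countably many such sums form a dense set of test functions on $\overline\D\setminus\mathcal Z$. Now take $G$ to be a function of $(g_v,c_0)$. The pairing $\langle\phi^v,u\rangle$ does not depend on $c_0$, so
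\[
\bN_0\big[e^{\langle\phi^v,u\rangle}\,\big|\,g_v\big]=\exp\Big(Q\int (u\circ g_v)\,\rho_0+\frac12(u,u)_\nabla\Big).
\]
By density, this determines the conditional law of $\langle\phi^v,\cdot\rangle$ on all test functions on $\overline\D\setminus\mathcal Z$.

The same formula holds for a sample $\phi'$ of $\LF_\D$ conditioned on $g_v^*\phi'(\rho_0)=0$. Given $g_v$, we can therefore couple the two fields so that $\phi^v-\phi'$ is harmonic on $\overline\D\setminus\mathcal Z$ with Neumann conditions. By Lemma~\ref{L:contact}, this function is $o(\log(1/r))$ at distance $r$ from $\mathcal Z$. Its singularities are thus removable, so it is constant. The constant is zero because $c_0=0$.

Restoring $c_0$, the conditional measure of $\phi^v$ given $g_v$ is a positive finite multiple of $\LF_\D$. We absorb the multiple into $m_v$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:main} and~\ref{T:weld}]
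By Proposition~\ref{P:unique}, it remains to construct a restriction law for a simple pattern. By Proposition~\ref{P:indep}, the triple $(g_v,\phi^v,\cD_v)$ has the law \eqref{E:onehole} under $\bN$. By Proposition~\ref{P:AHS} and (W3), welding $\cD_v$ to $(\D,\phi^v)$ gives a map $f_v^\#$ and a field with law $\sigma\otimes\LF_{\Chat}$, independent of $g_v$.

The deformation $F$ is $f_v^\#\circ g_v$ followed by a M\"obius map that does not depend on the field. Since $\LF_{\Chat}$ is M\"obius invariant, $(F,\Phi)$ has law $\mu^\#\otimes\LF_{\Chat}$ for some measure $\mu^\#$. This measure does not depend on $v$, because $(F,\Phi)$ does not. It is finite by \eqref{E:zero} and Proposition~\ref{P:finite}(i), so we may normalise it. For every $v$, the map $f_v^\#$ has law $\sigma$ and is independent of $g_v$. By Proposition~\ref{P:koebe}, $\mu^\#$ is a restriction law.
\end{proof}

\section{Applications}\label{S:app}

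\subsection{Triangulations}

\begin{proof}[Proof of Corollary~\ref{C:KAT}]
Fix one $G$-packing as the pattern. The faces of any other $G$-packing are Jordan domains with three marked boundary points. There is a unique conformal map between corresponding faces that matches these points. Together, these maps form a continuous injection of $K$. It extends to the holes by the Schoenflies theorem. So $G$-packings correspond bijectively to deformations. The correspondence commutes with M\"obius maps and with the maps $\Psi$ of Definition~\ref{D:restriction}. Theorem~\ref{T:main} now applies.
\end{proof}

Call this law $\mu_G^\#$. Uniqueness yields a consistency property that is not apparent from \eqref{E:N}.

\begin{corollary}\label{C:consistent}
Let $G'\subset G$ be a subgraph that is itself a triangulation. Forgetting the holes outside $G'$ sends $\mu^\#_G$ to $\mu^\#_{G'}$.
\end{corollary}

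\begin{proof}
For the smaller packing, the measure \eqref{E:restriction} comes from the part of $\mu_D$ on which $\Chat\setminus D$ lies in a hole of $G'$. Conformal maps preserve this part, as we saw in the proof of Proposition~\ref{P:koebe}. So the image measure satisfies conformal restriction, and Corollary~\ref{C:KAT} identifies it.
\end{proof}

\subsection{The Apollonian packing}
Let $G_0$ be the tetrahedron. Obtain $G_{n+1}$ from $G_n$ by inserting a vertex of degree three in each face. The union $G_\infty$ is the contact graph of the Apollonian circle packing. The infinite Kleinian group of M\"obius symmetries of this packing acts on $G_\infty$ by automorphisms.

\begin{corollary}
For every $\kappa\in(0,4)$, there is a unique probability law on families $(H_v)_{v\in G_\infty}$, modulo M\"obius maps, such that for each $n$ the holes in $G_n$ form a $G_n$-packing satisfying conformal restriction. This law is invariant under relabelling by every M\"obius symmetry of the Apollonian packing.
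\end{corollary}

\begin{proof}
Existence and uniqueness follow from Corollaries~\ref{C:KAT} and~\ref{C:consistent} and Kolmogorov's extension theorem. A symmetry maps $G_n$ onto a triangulation contained in some $G_N$, and it preserves orientation. By Corollary~\ref{C:consistent}, the relabelled holes again have law $\mu^\#_{G_n}$.
\end{proof}

In particular, this gives a conformally covariant ensemble of infinitely many SLE$_\kappa$ loops for $\kappa\le8/3$, where there is no conformal loop ensemble.

\section{Open questions}\label{S:open}

Our proof does not cover $\cm=1$. The welding inputs are subcritical, and Lemma~\ref{L:apriori} uses $Q>2$. The count \eqref{E:count}, on the other hand, does not depend on $\kappa$.

\begin{open}
Does Theorem~\ref{T:main} hold for $\kappa=4$?
\end{open}

If $\sigma$ is replaced by the point mass at the identity, the condition in Proposition~\ref{P:koebe} says that every loop is a circle. We have not proved the corresponding limit theorem.

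\begin{open}
Does $\mu_G^\#$ converge to the circle packing of $G$ as $\kappa\to0$?
\end{open}

\begin{open}
Is the residual set of the random Apollonian packing homeomorphic to the Apollonian gasket? What is its Hausdorff dimension as a function of $\kappa$?
\end{open}

\end{document}
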